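\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\sech}{sech}
\newcommand{\av}[1]{\langle #1\rangle}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cH{\mathcal H}
\def\cL{\mathcal L}\def\cN{\mathcal N}\def\cW{\mathcal W}
\def\sV{\mathsf V}\def\sF{\mathsf F}\def\Rr{\mathbb R}\def\Cc{\mathbb C}
\def\vp{\varphi}\def\tp{\tilde\varphi}\def\eps{\varepsilon}\def\p{\partial}
\def\sn{\sin\tfrac x2}\def\cs{\cos\tfrac x2}
\def\inn{\mathrm{in}}\def\out{\mathrm{out}}

\title{Proof of the recurrence of modulational instability of Stokes waves in deep water}
\author{Claude}
\date{Autonomous unpublished manuscript}

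\begin{document}
\begin{abstract}
Computations indicate that, as a Stokes wave in deep water steepens, its stability spectrum undergoes four bifurcations over and over in the same order. We prove that this cycle repeats infinitely often. We also prove that the dispersion relation for perturbations with arbitrary Floquet exponent is asymptotically periodic in the logarithm of the crest speed. For waves of any amplitude, we show that zero is an eigenvalue for at most one Floquet exponent in $(0,\frac12]$, and only in an explicit part of the range where the Benjamin--Feir instability is absent.
\end{abstract}
\maketitle

\section{Introduction}
A Stokes wave is a periodic gravity wave that travels at a constant speed $c$ on an irrotational, inviscid fluid. We take the depth to be infinite, the wavelength to be $2\pi$ and gravity to be $1$. Perturbations of the form $e^{\lambda t+i\mu x}U(x)$, with $U$ periodic, are governed by a linear operator $\cL_\mu$. Nguyen and Strauss \cite{NS} proved that if the amplitude $\eps$ is small and $|\mu|<\mu_0(\eps)$, then $\cL_\mu$ has an eigenvalue close to $\frac i2\mu+\frac1{2\sqrt2}|\mu\eps|$. This is the {\it modulational instability} of Benjamin and Feir \cite{BF}. In the present paper neither the amplitude nor $\mu$ is assumed to be small.

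Deconinck, Dyachenko and Semenova \cite{DDS} computed the spectrum up to very steep waves. They saw four events near $\lambda=0$: (a) a modulational instability is born at an extremum of the speed; (b) it leaves the origin; (c) a new instability appears at a period-doubling point, where $\mu=\frac12$; (d) an eigenvalue with $\mu=0$ crosses the origin at an extremum of the energy. They conjectured that these events recur in this order infinitely often (see also \cite[Section 1.3]{DMP}). We prove that they do.

To state the results, let $\mathscr C$ be the connected set of Stokes waves that contains the small ones. We parametrize it by $\nu=q^3/c\in(0,1)$, where $q$ is the fluid speed at the crest in the moving frame. Thus $\nu\to0$ at the highest wave. Let $I$ be the mean momentum and let $\av{Y^2}$ be the mean square of the elevation in the conformal variable. Put
\begin{equation}\label{thresholds}
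\begin{gathered}
\sigma=\frac{dI}{dc}\in\Rr\cup\{\infty\},\qquad N=\frac Ic,\qquad b=\frac{4\av{Y^2}}{c^2},\\
\sigma_*=\frac{25N^2}{5N-b},\qquad \sigma_\mu=5N+b-\frac{\mu(2N+b)^2}{1-\mu(c^2-b)}\quad(0\le\mu\le\tfrac12).
\end{gathered}
\end{equation}
If $\sigma\notin\{0,\sigma_*,\infty\}$ and $\mu$ is small, the eigenvalues near the origin are an imaginary pair $\pm i\sqrt{|\mu|}+O(\mu)$ and
\begin{equation}\label{long}
\lambda_\pm=\frac{ic(\sigma-5N)}{2\sigma}\,\mu\pm\frac{5I}{2\sigma}\sqrt{\frac\sigma{\sigma_*}-1}\;|\mu|+O(\mu^2).
\end{equation}
So long waves are unstable for $\sigma>\sigma_*$ and stable for $\sigma<\sigma_*$. This is Lighthill's criterion \cite{Li}, whose spectral form is studied in \cite{DMP}; we rederive it in Section 3. Our first theorem treats all the remaining values of $\mu$.

\begin{theo}\label{theo:all}
Every wave in $\mathscr C$ satisfies $0<\sigma_{1/2}<\sigma_0<\sigma_*$, and the following hold.
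\begin{itemize}
\item[(i)] There is at most one $\mu\in(0,\frac12]$ for which zero is an eigenvalue of $\cL_\mu$. If there is one, the eigenvalue is geometrically simple and $\sigma_\mu\le\sigma<\sigma_0$.
\item[(ii)] Every $\mu\in(0,\frac12]$ occurs in this way on any arc of $\mathscr C$ along which $\sigma$ stays finite and passes from above $\sigma_0$ to below $\sigma_{1/2}$.
\item[(iii)] If $\sigma\notin\{0,\sigma_*,\infty\}\cup[\sigma_{1/2},\sigma_0)$, then in a disc about the origin the union of the spectra of all the $\cL_\mu$ consists only of the four long-wave branches above. It is purely imaginary there if and only if $\sigma<\sigma_*$.
\end{itemize}
\end{theo}

Let $\kappa=0.714\dots$ be the positive root of $\kappa\tanh(\pi\kappa/2)=1/\sqrt3$.

\begin{theo}\label{theo:rec}
There are four sequences $\nu^a_n>\nu^b_n>\nu^c_n>\nu^d_n>\nu^a_{n+1}$, each asymptotic to a positive constant times $e^{-n\pi/\kappa}$, with the following properties for $\nu\le\nu_1^a$.
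\begin{itemize}
\item[(a)] The speed has its extrema exactly at the points $\nu_n^a$.
\item[(b)] Long waves are unstable on $(\nu_n^b,\nu_n^a)$, and stable on $(\nu_{n+1}^a,\nu_n^b)\setminus\{\nu_n^d\}$. If $\sigma$ ranges over a compact subset of $(\lim_{\nu\to0}\sigma_*,\infty)$ and $n$ is large, then the instability \eqref{long} holds on a band $0<|\mu|<\mu_0$ independent of $n$.
\item[(c)] Zero is an eigenvalue of $\cL_{1/2}$ exactly at the points $\nu_n^c$. At each of them a positive eigenvalue of $\cL_{1/2}$ branches from zero.
\item[(d)] The momentum, hence the energy, has its extrema exactly at the points $\nu_n^d$.
\end{itemize}
Moreover, the whole spectrum recurs. There are holomorphic functions $\Delta_\nu(\lambda,\mu)$ and $\Delta^\gamma(\lambda,\mu)\not\equiv0$ on $\Cc\times\{|\mu|<1\}$, the latter continuous and $\pi$-periodic in $\gamma\in\Rr$, such that for $0\le\mu\le\frac12$ the zeros of $\Delta_\nu(\cdot,\mu)$ are the eigenvalues of $\cL_\mu$, and
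\begin{equation}\label{recur}
\Delta_\nu-\Delta^{\kappa\log\nu}\to0\quad\text{locally uniformly as }\nu\to0.
\end{equation}
In particular, if $\nu\to0$ and $\kappa\log\nu\to\gamma$ modulo $\pi$, then for all but finitely many $\mu\in[0,\frac12]$ the spectrum of $\cL_\mu$ converges locally to the discrete set of zeros of $\Delta^\gamma(\cdot,\mu)$.
\end{theo}

Most rigorous work on this subject concerns small waves. Bridges and Mielke \cite{BM} proved the instability in finite depth. After \cite{NS}, Berti, Maspero and Ventura \cite{BMV} obtained the complete figure eight. Instabilities away from the origin were found in finite depth in \cite{BCMV}, and for generic waves of any amplitude in \cite{RSY}. Computer-assisted proofs for particular waves are given in \cite{CH}. The preprint \cite{NE} concerns growth rates that diverge near the highest wave, whereas \eqref{recur} concerns bounded $\lambda$.

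The restabilization of long waves was computed by Longuet-Higgins \cite{LH}, and the first period doubling by Chen and Saffman \cite{CS}. The number $\kappa$ and the matching of an inner and an outer flow come from the formal theory of Longuet-Higgins and Fox \cite{LHF}. Buffoni, Dancer and Toland \cite{BDT}, building on Plotnikov \cite{Pl}, proved that $\mathscr C$ carries infinitely many subharmonic bifurcation points, but did not locate them. The work closest to ours is that of Dyachenko, Marangell and Pelinovsky \cite{DMP}. They derive a normal form for each of the events (a)--(d) under structural assumptions, and they compute the first two cycles numerically.

Two points remain open. First, the shapes of the unstable curves at (c) and (d) depend on the signs of certain coefficients in \cite{DMP}, which we do not determine. Second, Theorem \ref{theo:rec} excludes an initial part of the branch. There Theorem \ref{theo:all} still confines (c) to the values of $\sigma$ between those of (b) and (d), but we do not prove that each event occurs only once per cycle.

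The paper is organized as follows.

In Section 2 we introduce the self-adjoint operator $\cA=|D|-V$ and some explicit functions on which its action is known. Section 3 reduces the eigenvalue problem to a scalar equation and derives \eqref{long}.

Section 4 proves Theorem \ref{theo:all}. As was noted in \cite{NS}, the operator $|D+\mu|$ is affine in $\mu$. We use this both about $\mu=0$ and about $\mu=\frac12$. The second expansion produces a quadratic form with exactly one negative direction. The translation mode is a null vector of that form, and this forces all other eigenvalues to cross zero in the same direction.

In Section 5 we show that $\cA$ converges, as $\nu\to0$, to a self-adjoint operator that depends on the phase $\kappa\log\nu$. Section 6 proves Theorem \ref{theo:rec}. The facts that we need about the steady waves are proved in Appendix A.

\section{Stokes waves and the linearized operator}
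We write $\av f$ for the mean over a period and $(f,g)=\av{f\bar g}$. Let $D=-i\p_x$, $S=\operatorname{sign}D$ and $\cH=-iS$, so that $|D|=\cH\p_x$. These operators also act on antiperiodic functions, that is, those with $f(x+2\pi)=-f(x)$. A function is of {\it analytic type} if it has no negative frequencies.

\subsection{Conformal variables}
The Riemann map of the lower half-plane parametrizes the surface as $(\zeta(x),Y(x))$, where $\zeta=x+\cH Y$ and $Y$ is even with its crest at $x=0$. Put
\[
W=\frac1{\zeta'-iY'}=|W|e^{-i\theta}=\vp_0-i\vp,\qquad J=|W|^{-2},\qquad G=c^2|W|^3.
\]
Then $\log W$ is of analytic type with mean zero. Hence $\tp:=\cH\vp=\vp_0-1$. Bernoulli's law is
\begin{equation}\label{bern}
c^2|W|^2+2Y=c^2.
\end{equation}
It gives $\av{Y\zeta'}=0$, so that $N=\av{Y|D|Y}=-\av Y$. Differentiating \eqref{bern} yields Nekrasov's equation
\begin{equation}\label{nek}
|D|\theta=\frac{\sin\theta}G,\qquad G=\nu+3\int_0^x\sin\theta .
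\end{equation}
Conversely, a smooth odd solution with $\nu>0$ and $0<\theta<\frac\pi2$ on $(0,\pi)$ determines a Stokes wave, with $\log c^2=\av{\log G}$. The set $\mathscr C$ is the connected component of such solutions that contains the small waves. We use the theorem of Amick \cite{Am} that $\theta<31.15^\circ$ on $\mathscr C$. In particular,
\begin{equation}\label{amick}
\sin^2\theta<0.27,\qquad\tan^2\theta<0.37.
\end{equation}

Let $V=\cos\theta/G-\theta'$ and $\cA=|D|-V$. Since $W'/W=\sin\theta/G-i\theta'$, we have
\begin{equation}\label{phi}
\vp_0'=V\vp,\qquad\vp'=c^{-2}J-V\vp_0 .
\end{equation}
The same formula gives Plotnikov's identity \cite{Pl}: for $h$ of analytic type,
\begin{equation}\label{plot}
\cA\RE(Wh)=\IM(Wh')-c^{-2}J\RE h .
\end{equation}
The linearized operator of \cite[Section 3]{NS} is, for waves of any amplitude,
\begin{equation}\label{L}
\cL_\mu=\begin{bmatrix}(\p_x+i\mu)\circ p&|D+\mu|\\-p^2V&p(\p_x+i\mu)\end{bmatrix},\qquad p=\frac cJ .
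\end{equation}
Indeed, the coefficients there are $p=c\vp_0/\zeta'$ and $(1-cp\vp')/\zeta'$, and \eqref{phi} puts them in this form. The spectrum is $1$-periodic in $\mu$, and is conjugated under $\mu\to-\mu$. So we may take $0\le\mu\le\frac12$.

\subsection{Some inequalities}
Let $\phi$ be smooth, odd and positive on $(0,\pi)$, with $\phi'(0)\phi'(\pi)\ne0$. The singular integral for $|D|$ gives, for real odd $v$, the ground state formula
\begin{equation}\label{ground}
(|D|v,v)-\Big\langle\frac{|D|\phi}\phi v^2\Big\rangle=\frac1{2\pi^2}\int_0^\pi\!\!\int_0^\pi\frac{\sin x\sin x'\,\phi(x)\phi(x')}{(\cos x-\cos x')^2}\Big(\frac v\phi(x)-\frac v\phi(x')\Big)^2dx\,dx'.
\end{equation}
Moreover, $|D|^{-1}$ acts on odd functions by the kernel
\begin{equation}\label{K}
K(x,x')=\frac1\pi\log\Big|\frac{\sin\frac12(x+x')}{\sin\frac12(x-x')}\Big|\ge\frac{\sin x\sin x'}{2\pi},\qquad 0<x,x'<\pi.
\end{equation}
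Thus we may take $\phi=\theta$ or $\phi=\vp$ in \eqref{ground}.

\begin{lemm}\label{lemm:ineq}
On odd functions $\cA$ is nonnegative, with kernel spanned by $\vp$. Furthermore,
\[
V\ge c^{-2}J,\qquad 1<c^2\le\tfrac{25}{16},\qquad N<0.44,\qquad 0<b\le4N.
\]
Consequently $\sigma_\mu$ is strictly decreasing in $\mu$, and $0<\sigma_{1/2}<\sigma_0<\sigma_*$.
\end{lemm}
\begin{proof}
Taking $h=i$ in \eqref{plot} gives $\cA\vp=0$, so the first assertion follows from \eqref{ground}. The bound on $V$ is Wu's form of the Taylor sign condition \cite{Wu}: by \eqref{bern},
\[
c^2|W|^2V=\zeta'+c^2\IM(\bar WW')=1+c^2\Big(\RE(\bar W|D|W)-\tfrac12|D|\,|W|^2\Big)\ge1 .
\]
The first Fourier coefficient of $W^{-3}$, together with \eqref{nek}, gives
\[
\av{G^{-1}\sin3\theta\sin x}=3c^{-2}\av{\theta\sin x}=3c^{-2}\av{G^{-1}\sin\theta\sin x}.
\]
So $c^{-2}$ is a weighted average of $1-\frac43\sin^2\theta$, and \eqref{amick} bounds $c^2$.

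Let $y=\eta$ be the surface in the physical variables, so that $\eta$ has mean zero. The Dirichlet integral per period of its harmonic extension is $2\pi N$. Comparison with $\eta e^{y-\eta}$ and Poincar\'e's inequality give
\[
N\le\tfrac12\av{\eta'^2(1-\eta)^2+\eta^2}\le\tfrac12(0.37\cdot1.37+0.37)<0.44.
\]
Next let $v=\cH Y$. Since $(\cA v,v)\ge0$ and $J=(1+v')^2+Y'^2$,
\[
c^2N\ge\av{Jv^2}\ge\av{v^2}+\av{vY'}^2=\av{v^2}+N^2=\av{Y^2}.
\]
Finally, $(2N+b)^2\le(5N+b)(\frac45N+b)$ and $\frac45N<2-c^2$. Hence $\sigma_{1/2}>0$. The other assertions are clear from \eqref{thresholds}.
\end{proof}

\subsection{Explicit solutions}
The next proposition is proved in Appendix A.
\begin{prop}\label{prop:branch}
The set $\mathscr C$ is an analytic curve parametrized by $\nu\in(0,1)$. For each wave and each smooth even $F$, there are a smooth even $u$ and a constant $\alpha$ such that $\cA u=F+\alpha$. For $F=0$ such pairs $(u,\alpha)$ form a one-dimensional space.
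\end{prop}
A dot will denote $\nu\p_\nu$. Let $h_1=\frac12c^2-Y-i\cH Y$, and put
\[
\vp_1=\RE(Wh_1),\qquad u_*=\RE(W\dot h_1).
\]
We apply \eqref{plot} to $1$, $h_1$ and $\dot h_1$. Since $h_1'=i-i/W$ and $\RE h_1=\frac12c^2|W|^2$, we find
\begin{equation}\label{explicit}
\cA\vp_0=-c^{-2}J,\qquad\cA\vp_1=\tp-\tfrac12,\qquad\cA u_*=\alpha:=-\dot c/c .
\end{equation}
The mean of a product of functions of analytic type is the product of their means. With \eqref{bern}, this gives
\begin{equation}\label{means}
\av{\vp_0\tp}=\frac N{c^2},\qquad\av{\vp_1}=\frac{c^2}2+N,\qquad\av{\vp_1\tp}=\frac{2N+b}4,\qquad\beta:=\av{u_*}=c\dot c+\dot N .
\end{equation}
We have $u_*\ne0$. Otherwise $\dot c=0$ and $\dot Y(0)=0$, which contradicts $c\nu=(c^2-2Y(0))^{3/2}$. Therefore $(\alpha,\beta)\ne0$, since otherwise $u_*$ would be orthogonal to every $F$ by Proposition \ref{prop:branch}. Thus $\sigma$ is well defined, and
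\begin{equation}\label{slope}
\sigma=N-c^2-\beta/\alpha .
\end{equation}
The even part of $\cA$ is invertible precisely when $\sigma\ne\infty$. In that case we write $[f,g]=(\cA^{-1}f,g)$ for even $f,g$. Then \eqref{explicit} and \eqref{means} yield
\begin{equation}\label{gram}
\begin{gathered}
{}[J,J]=[J,1]=-c^2,\qquad[J,\tp]=-N,\qquad[1,1]=N-c^2-\sigma,\\
[1,\tp]=\tfrac12(3N-\sigma),\qquad[\tp,\tp]=\tfrac14(\sigma_0-\sigma).
\end{gathered}
\end{equation}

\section{Long-wave perturbations}
Put $\lambda=i\omega$, $\rho=1/p$ and $U=(\rho u,i\psi)$. The equation $\cL_\mu U=\lambda U$ becomes
\[
(\omega\rho-D-\mu)u=|D+\mu|\psi,\qquad(\omega\rho-D-\mu)\psi=Vu .
\]
Let $\Lambda_\mu$ be the inverse of $|D|+\mu S$ on functions of mean zero, extended by zero on constants. Put $e=\omega\rho-\mu$ and $\psi_0=\av\psi$. Eliminating $\psi-\psi_0$, we obtain for $0\le\mu<1$ the equivalent system
\begin{equation}\label{pencil}
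\mathcal Qu+\psi_0e=0,\qquad\av{eu}=\mu\psi_0,\qquad\mathcal Q=\cA+\mu S-\omega(\rho S+S\rho)+\omega^2\rho\Lambda_\mu\rho .
\end{equation}
It is holomorphic in $(\omega,\mu)$ for $|\mu|<1$, and Hermitian for real $(\omega,\mu)$.

\begin{prop}\label{prop:long}
Suppose that $\sigma\notin\{0,\sigma_*,\infty\}$. For small $\mu\ge0$, the spectrum of $\cL_\mu$ in a fixed disc about the origin consists of an imaginary pair $\pm i\sqrt\mu+O(\mu)$ and the eigenvalues \eqref{long}. The latter are imaginary if $\sigma<\sigma_*$.
\end{prop}
\begin{proof}
The kernel of $\cA$ is spanned by $\vp$. So the Lyapunov--Schmidt method reduces \eqref{pencil} to a holomorphic matrix
\[
\begin{bmatrix}f&g\\g^*&-\mu-r\end{bmatrix},
\]
which is Hermitian for real arguments. We write $O_k$ for terms of order $k$ in $(\omega,\mu)$. Since $J\vp=-Y'$, we have $(J\cH+\cH J)\vp=1-J$. Hence
\[
\mathcal Q\vp=ik+\omega^2\rho\Lambda_\mu\rho\vp,\qquad k:=\mu\tp+\frac\omega c(J-1).
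\]
Both $k$ and $e$ are even. For real arguments we therefore have $r=[e,e]+O_3$, $g^*=-i[k,e]+O_3$ and $f=f_2+O_3$, where by \eqref{gram}
\[
f_2=N\frac{\omega^2}{c^2}-[k,k]=\sigma\frac{\omega^2}{c^2}-(\sigma-5N)\frac{\omega\mu}c+\frac{\sigma-\sigma_0}4\mu^2 .
\]
At $\mu=0$ we have $[e,e]=-\omega^2$ and $[k,e]=0$. The characteristic function is thus
\[
\mathcal P=(\mu+r)f+gg^*=\mu f_2-\sigma c^{-2}\omega^4+\mu O_3+O(\omega^5).
\]
It has four small roots, and it is real for real arguments. If $\omega=\sqrt\mu\,w$, then $\mu^{-2}\mathcal P=\sigma c^{-2}w^2(1-w^2)+O(\sqrt\mu)$. This gives two simple real roots. If $\omega=\mu w$, then $\mu^{-3}\mathcal P=f_2(w,1)+O(\mu)$. The discriminant of $f_2(\cdot,1)$ is $25c^{-2}N^2(1-\sigma/\sigma_*)\ne0$, so the implicit function theorem gives the other two roots.
\end{proof}
For small waves, $\sigma\sim1$ and $N\sim5N-b\sim\eps^2/2$. Then \eqref{long} reduces to the expansion of \cite{NS}.

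\section{The zero eigenvalue for all Floquet exponents}
For $\omega=0$ and $0<\mu<1$, the system \eqref{pencil} says that $u$ lies in the kernel of
\[
\cA_\mu=|D+\mu|-V=\cA+\mu(S+\Pi),\qquad\Pi u=\av u .
\]
Let $\cB$ denote $|D|-V$ on antiperiodic functions. Multiplication by $e^{ix/2}$ conjugates $\cA_\mu$ to $\cB+(\mu-\frac12)S$. The subscripts $+$ and $-$ will denote even and odd parts, and $n(\cdot)$ the number of negative eigenvalues.

For periodic $v$ we have $|D|(e^{\pm ix/2}v)=e^{\pm ix/2}(|D|v\pm\frac12Sv+\frac12\av v)$. Hence \eqref{explicit} gives
\begin{equation}\label{half}
\cB(\vp\cs)=-\tfrac12\tp\sn,\qquad\cB(\vp\sn)=\tfrac12\tp\cs,\qquad\cB(\vp_0\sn)=-\Psi\sn,
\end{equation}
where
\[
\Psi=c^{-2}J+\tfrac12\vp\cot\tfrac x2-\tfrac12 .
\]

\subsection{The odd antiperiodic operator}
The idea of combining a nodal count with two explicit elements of the range is borrowed from Frank and Lenzmann \cite{FL}.
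\begin{lemm}\label{lemm:odd}
For every wave in $\mathscr C$, the operator $\cB_-$ is invertible and $n(\cB_-)=1$.
\end{lemm}
\begin{proof}
Let $\Omega=(0,\pi)\times(-\infty,0)$. For $U\in H^1(\Omega)$ vanishing on $x=0$, with trace $u$ on $y=0$, put
\[
\mathcal E(U)=\iint_\Omega|\nabla U|^2-\int_0^\pi Vu^2 .
\]
Then $\mathcal E(U)\ge\pi(\cB_-u,u)$, with equality exactly for the harmonic extension
\[
U=\sum_{k\ge0}d_ke^{(k+\frac12)y}\sin(k+\tfrac12)x .
\]
If $U$ also vanishes on $x=\pi$, then $\mathcal E(U)\ge0$ by Lemma \ref{lemm:ineq}. Equality then holds only for multiples of the periodic harmonic extension of $\vp$, which is positive in $\Omega$. By Hopf's lemma this extension does not satisfy the Neumann condition on $x=\pi$. So the first eigenvalue of $\cB_-$ is negative. Its eigenfunction is positive on $(0,\pi)$, again by Hopf's lemma. The second eigenvalue tends to $\frac12$ as $\nu\to1$, so it suffices to show that it never vanishes.

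Suppose that it vanishes, with eigenfunction $u$ and extension $U$. Then $u$ changes sign on $(0,\pi)$. The restriction of $U$ to any nodal domain has $\mathcal E=0$. If there were three nodal domains, some combination of two such restrictions would have trace orthogonal to the first eigenfunction. It would then be harmonic and vanish on an open set, which is impossible. So there are exactly two. Each of them reaches the line $x=\pi$, by the preceding paragraph.

Now follow $\p\Omega$ from $(0,0)$ to $(\pi,0)$ and then down the line $x=\pi$. Since the two nodal domains are connected and disjoint, $U$ changes sign at most twice along this path. It takes both signs on each of the two sides. Hence, after changing the sign of $u$, there is $x_0\in(0,\pi)$ such that
\[
u\ge0\ \text{ on }(0,x_0),\qquad u\le0\ \text{ on }(x_0,\pi),\qquad U(\pi,y)\ge0\ \text{ for large }|y| .
\]
Put $v=u\sn$. Then $\av v=d_0/2\ge0$. Also $\av{v\tp}=\av{v\Psi}=0$ by \eqref{half}. By \eqref{phi}, $\tp$ is strictly increasing on $(0,\pi)$, so
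\[
-\tp(x_0)\av v=\av{v(\tp-\tp(x_0))}<0 .
\]
Thus $\tp(x_0)>0$, and in particular $|W(x_0)|>1$.

Recall that $|W|$ is increasing on $(0,\pi)$. Where $|W|\le1$ we have $\tp\le0$, and $\Psi>0$ because $c^2<2$. Where $|W|\ge1$, \eqref{phi} and Lemma \ref{lemm:ineq} give
\[
\vp'\le c^{-2}J(1-\vp_0)\le|W|-\vp_0\le\vp .
\]
Since $(\vp\cot\frac x2)'=(\vp'-\vp/\sin x)\cot\frac x2$, the function $\Psi$ is strictly decreasing there.

We claim that $\Psi(x_0)>0$. If not, then $\phi=\vp_0\sn$ satisfies $\cB\phi>0$ on $(x_0,2\pi-x_0)$. Let $u_-$ be the odd antiperiodic function equal to $\min(u,0)$ on $(0,\pi)$. Formula \eqref{ground}, rescaled to period $4\pi$, gives $(\cB u_-,u_-)>0$. This contradicts $\mathcal E(\min(U,0))=0$.

It follows that $\Psi-\Psi(x_0)\tp/\tp(x_0)$ is positive on $(0,x_0)$ and negative on $(x_0,\pi)$. It cannot be orthogonal to $v$, a contradiction.
\end{proof}

\subsection{Monotonicity in $\mu$}
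The next argument is of the kind used in Pontryagin spaces with one negative square.
\begin{lemm}\label{lemm:mono}
For $0<\mu_1<\mu\le\frac12$,
\[
n(\cA_{\mu_1})-n(\cA_\mu)=\sum_{\mu_1<\mu'\le\mu}\dim\ker\cA_{\mu'}.
\]
\end{lemm}
\begin{proof}
On antiperiodic functions, $S$ is unitary and exchanges parity. By Lemma \ref{lemm:odd}, the operator $\cC=S\cB_-^{-1}S$ on even functions is injective and has one negative eigenvalue. So $\cC$ is not nonpositive on any two-dimensional subspace. Put $z=(\mu-\frac12)^2$. Taking a Schur complement gives
\[
n(\cA_\mu)=1+n(\cB_+-z\cC),\qquad\dim\ker\cA_\mu=\dim\ker(\cB_+-z\cC).
\]
Let $w_0=\vp\sn$. We have $\cH w_0=\tp\sn$ and $\cH(\vp\cs)=\tp\cs$. Hence \eqref{half} gives
\[
\cC w_0=2\tp\cs=4\cB_+w_0,\qquad(\cC w_0,w_0)=\av{\vp\tp\sin x}=0 .
\]
The last equality holds because $-2\vp\tp=\IM(W-1)^2$ has no frequencies $\pm1$.

Now let $w\ne0$ satisfy $\cB_+w=z\cC w$ with $0\le z<\frac14$. Then $(\cC w,w_0)=0$, and $w$ is not a multiple of $w_0$. If $(\cC w,w)\le0$, then $\cC$ would be nonpositive on the span of $w$ and $w_0$. Therefore $(\cC w,w)>0$. Thus every zero eigenvalue of $\cB_+-z\cC$ has a negative derivative in $z$, and the lemma follows.
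\end{proof}

\subsection{Proof of Theorem \ref{theo:all}}
Let $\cA^\perp$ be the quadratic form of $\cA$ on the even functions orthogonal to $\tp$. We first find when $\cA^\perp+t\Pi$ is degenerate, for $0\le t\le\frac12$. A null vector satisfies $\cA u+t\av u\in\Cc\tp$ and $\av{u\tp}=0$. By \eqref{explicit} it is a combination of $\vp_1$ and $u_*$. Also $\av{u_*\tp}=\alpha\av{\vp_1}+\beta/2$. So, by \eqref{means}, the two conditions have the determinant
\begin{equation}\label{det}
\begin{vmatrix}t\av{\vp_1}-\frac12&\alpha+t\beta\\ \av{\vp_1\tp}&\alpha\av{\vp_1}+\frac12\beta\end{vmatrix}
=-\frac{1-t(c^2-b)}{4c}\,(\dot I-\sigma_t\dot c).
\end{equation}
Thus $\cA^\perp+t\Pi$ is degenerate if and only if $\sigma=\sigma_t$. A null vector of $\cA^\perp$ must have nonzero mean, since otherwise it would be a null vector for every $t$.

Next we split $u$ into an even part, an odd part orthogonal to $\vp$, and a multiple of $\vp$. On the second part $\cA_\mu$ is positive definite. Eliminating it subtracts from the even part a term $\mu^2\mathcal K$, where $\mathcal K\ge0$ is bounded and independent of $\mu$. The coefficient of $\vp$ enters the quadratic form only through its product with $\mu\av{u\tp}$. Therefore
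\begin{equation}\label{second}
n(\cA_\mu)=1+n(\cA^\perp+\mu\Pi-\mu^2\mathcal K),
\end{equation}
and the two forms in \eqref{second} have the same nullity. Since $\Pi$ is positive on the null space of $\cA^\perp$, we conclude that
\begin{equation}\label{smallmu}
\cA_\mu\text{ is invertible for small }\mu>0,
\end{equation}
with $n(\cA_\mu)=1+n(\cA^\perp)$. Lemma \ref{lemm:mono} and \eqref{second} now give, for all $0<\mu\le\frac12$,
\begin{equation}\label{count}
\sum_{0<\mu'\le\mu}\dim\ker\cA_{\mu'}=1+n(\cA^\perp)-n(\cA_\mu)\le n(\cA^\perp)-n(\cA^\perp+\mu\Pi)\le1 .
\end{equation}
If the left side equals $1$, then $\cA^\perp+t\Pi$ is degenerate for some $t\in(0,\mu]$. So $\sigma=\sigma_t\in[\sigma_\mu,\sigma_0)$, which proves (i).

For finite $\sigma\ne\sigma_0$, the number $n(\cA_+)-n(\cA^\perp)$ is $1$ if $[\tp,\tp]<0$ and $0$ if $[\tp,\tp]>0$. By \eqref{gram} and \eqref{count},
\begin{equation}\label{jump}
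n(\cA_\mu)=n(\cA_+)\ \text{ if }\sigma>\sigma_0,\qquad n(\cA_\mu)=n(\cA_+)+1\ \text{ if }\sigma<\sigma_{1/2}.
\end{equation}
Since $n(\cA_+)$ is constant as long as $\sigma$ is finite, this proves (ii).

Under the hypothesis of (iii), $\cL_\mu$ is invertible on every interval $\mu_0\le\mu\le\frac12$ with $\mu_0>0$. By compactness, its spectrum avoids a fixed disc there. Proposition \ref{prop:long} describes the rest. The inequalities among the thresholds are in Lemma \ref{lemm:ineq}. \qed

\section{The operator $\cA$ for steep waves}
Let $\varrho=|1-e^{ix}|$, $\ell=\log\nu$ and $v_*=1/\sqrt3$. On $(0,\pi)$ we use the variable $s=\log\tan\frac x2$, so that $\p_s=\sin x\,\p_x$ and $\sin x=\sech s$. We write $\sV=V\sin x$ and $\sF=F\sin x$. Our norms are
\[
\|f\|_a^2=\int_0^\pi|f|^2\varrho^{-1-2a}dx,\qquad|g|_a=\|e^{as}g\|_{L^2(\Rr)},\qquad\|g\|_{(r)}=\|g\|_{L^2(r,r+1)}.
\]
Note that $|\sF|_{\mp a}\le C\|\varrho F\|_{\pm a}$ for $|a|\le\frac12$. The following facts are proved in Appendix A.

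\begin{prop}\label{prop:unif}
There is $\delta\in(0,\frac18)$ such that the following hold uniformly for small $\nu$.
\begin{itemize}
\item[(i)] We have $G\asymp\nu+x$ on $(0,\pi)$ and $\vp\asymp x(\nu+x)^{-2/3}$ on $(0,\frac\pi2]$. As $\nu\to0$, both $G$ and $W$ converge uniformly. The numbers $c,N,b$ have positive limits, and $\dot c,\dot N,\dot b=O(\nu^\delta)$.
\item[(ii)] We have $\|\varrho\dot V\|_{-\delta}\le C\nu^\delta$ and $|\dot\sV+\p_s\sV|_{-\delta}\le C$. There are $\sV_\out=V_0\sin x$ and $\sV_\inn$, with $|\sV_\out|_\delta+|\sV_\inn|_{-\delta}<\infty$, such that
\[
|\sV-\sV_\out|_\delta+|\sV(\cdot+\ell)-\sV_\inn|_{-\delta}\le C\nu^\delta,\qquad\|\sV-v_*\|_{(r)}\le C\min(1,e^{\delta r}+e^{\delta(\ell-r)}).
\]
\item[(iii)] If $F(0)=0$ and $B=\|GF'+2F\sin\theta\|_{-\delta}$, then a solution in Proposition \ref{prop:branch} can be chosen with $|\alpha|\le CB$ and $|u(x)|\le CB(\nu+|x|^{1-\delta})$.
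\item[(iv)] Let $u$ be real, even, continuous, and periodic or antiperiodic. Suppose that $u=O(|x|^a)$ for all $a<1$, and that $|D|u=V_0u+\alpha$ away from the crests, with $\alpha=0$ in the antiperiodic case. Then $u=0$.
\end{itemize}
\end{prop}

\subsection{The logarithmic variable}
In the variable $s$, the kernel \eqref{K} is $\frac1\pi\log\coth\frac12|s-s'|$, whose Fourier transform is $\xi^{-1}\tanh\frac{\pi\xi}2$. It follows that $\sin x\,|D|$ acts on odd functions as the Fourier multiplier $M_-$ with symbol $\xi\coth\frac{\pi\xi}2$. On even functions it acts as the multiplier $M$ with symbol
\[
m(\xi)=\xi\tanh\frac{\pi\xi}2=\frac4\pi\sum_{k=1,3,\dots}\frac{\xi^2}{\xi^2+k^2}.
\]
The series shows that $\pm\kappa$ are the only roots of $m=v_*$ in $|\IM\xi|<1$. The function $\xi/m$ is bounded on $\IM\xi=\pm\delta$, and $\xi/(m+1)$ is holomorphic and bounded on $|\IM\xi|\le\frac12$. Hence, for smooth even $u$,
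\begin{equation}\label{deriv}
|u_s|_{\pm\delta}\le C|Mu|_{\pm\delta},\qquad\sup_r\|u_s\|_{(r)}\le C\big(\|u\|_\infty+\sup_r\|Mu\|_{(r)}\big).
\end{equation}

We also need a Green formula. Let $\chi_r=\chi(\cdot-r)$, where $\chi$ is smooth and equals $1$ for $s<-1$ and $0$ for $s>1$. Put
\[
\cW_r(u,v)=\int v\,[\chi_r,M]u\,ds .
\]
Off the diagonal, $M$ has the kernel $-\cosh(s-s')/(\pi\sinh^2(s-s'))$. So $\cW_r$ is a bounded form on $L^2(e^{-2a|s-r|}ds)$ for each $a<1$, uniformly in $r$. If $u,v=O(e^{a|s|})$ and $Mu,Mv\in L^2_{\rm loc}$, then mollification gives
\begin{equation}\label{green}
\int(\chi_r-\chi_{r'})(vMu-uMv)\,ds=\cW_r(u,v)-\cW_{r'}(u,v).
\end{equation}
The form $\cW_r$ vanishes on pairs of constants, and a direct computation gives
\begin{equation}\label{flux}
\cW_r\big(\RE(A_1e^{i\kappa s}),\RE(A_2e^{i\kappa s})\big)=\tfrac12m'(\kappa)\IM(A_1\bar A_2).
\end{equation}

\begin{lemm}\label{lemm:neck}
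Let $u$ be real and bounded, let $0<a<1$, and suppose that $g=(M-v_*)u$ satisfies $\|g\|_{(r)}\le\min(1,e^{ar}+e^{a(\ell-r)})$ for all $r$. Then there is an {\rm amplitude} $A\in\Cc$ such that
\[
|u(s)-\RE(Ae^{i\kappa s})|\le C_a(e^{as}+e^{a(\ell-s)}).
\]
The same holds if either exponential is deleted from both hypothesis and conclusion.
\end{lemm}
\begin{proof}
Write $(m-v_*)^{-1}=k_0(\xi^2-\kappa^2)^{-1}+\hat E$, where $k_0=2\kappa/m'(\kappa)$. Then $e^{a'|s|}E\in L^2$ for all $a'<1$. So $E*g$ obeys the asserted bound. The function $w=u-E*g$ solves $w''+\kappa^2w=-k_0g$. Now apply variation of constants, starting from $s=\ell/2$, or from $\pm\infty$ if an exponential is deleted.
\end{proof}

\subsection{The inner and outer limits}
An {\it inner solution} is a bounded real solution of $Mu=\sV_\inn u$ that has a limit at $-\infty$. By Lemma \ref{lemm:neck} it has an amplitude at $+\infty$.

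\begin{lemm}\label{lemm:inner}
An inner solution with zero amplitude vanishes. The amplitudes of all inner solutions lie on one line $\Rr A_0$.
\end{lemm}
\begin{proof}
The second assertion follows from \eqref{green} and \eqref{flux}. Suppose that $u$ has zero amplitude. Each application of Lemma \ref{lemm:neck} improves its decay rate by $\delta$, so $u=O(e^{-as})$ for all $a<1$.

Given $g\in C_c^\infty(\Rr)$, apply Proposition \ref{prop:unif}(iii) with $\sF=g(\cdot-\ell)$. Here $B\le C\nu^{\delta-1}$. Translate the solution by $\ell$ and pass to a weak limit. The term $\alpha\sech(s+\ell)$ disappears, and we obtain $v$ with
\[
(M-\sV_\inn)v=g,\qquad|v|\le Ce^{(1-\delta)s}.
\]
Then $\cW_r(u,v)\to0$ as $r\to\pm\infty$. So \eqref{green} gives $\int ug=0$, and $u=0$.
\end{proof}

Let $X$ and $X'$ be the spaces $L^2(\varrho^{2\delta-1}dx)$ and $L^2(\varrho^{1-2\delta}dx)$ on the circle. Thus $H^{1/2}\subset X\subset L^2\subset X'\subset H^{-1/2}$, and $S$ is bounded on $X$ and on $X'$.

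\begin{lemm}\label{lemm:compact}
Let $\nu\to0$ along a sequence with $e^{i\kappa\ell}\to e^{i\gamma}$. Let $u=u_\nu$ be smooth, real and even, with $\|u\|_\infty+\|\cA u\|_{X'}\le C$. Along a subsequence, $u\to u_\out$ uniformly on each half-line $s\ge r$, and $u_\out$ has an amplitude $A\in\Rr A_0e^{-i\gamma}$ at $-\infty$. If $A=0$, the convergence is uniform on $\Rr$. Moreover,
\begin{equation}\label{speed}
\av{\dot Vu^2}\to-\frac{\kappa m'(\kappa)}{2\pi}|A|^2 .
\end{equation}
\end{lemm}
\begin{proof}
We have $Mu=\sV u+\sF$, where $F=\cA u$ and $|\sF|_{\pm\delta}\le C$. By Proposition \ref{prop:unif}(ii) and \eqref{deriv}, both $|u_s|_\delta$ and $|u_s(\cdot+\ell)|_{-\delta}$ are bounded. So, along a subsequence, $u\to u_\out$ uniformly on right half-lines, and $u(\cdot+\ell)\to u_\inn$ uniformly on left half-lines. The limit $u_\inn$ is an inner solution.

Lemma \ref{lemm:neck} applies with $a=\delta$. Its amplitudes are bounded, and we may assume that they converge to $A$. Then $u_\out$ has amplitude $A$ and $u_\inn$ has amplitude $Ae^{i\gamma}$. If $A=0$, then $u_\inn=0$ by Lemma \ref{lemm:inner}, and Lemma \ref{lemm:neck} controls the region in between. This proves all but \eqref{speed}.

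Take $r=\ell/2$. By Proposition \ref{prop:unif}(ii), both $(1-\chi_r)\dot\sV$ and $\chi_r(\dot\sV+\p_s\sV)$ tend to zero in $L^1(\Rr)$. Differentiating the equation for $u$, we get
\[
\cW_r(u_s,u)=\int\chi_r(uMu_s-u_sMu)=\int\chi_r\sV_su^2-\int\sF(2\chi_ru_s+\chi_r'u).
\]
The last integral tends to zero by \eqref{deriv}. Hence $\pi\av{\dot Vu^2}=-\cW_r(u_s,u)+o(1)$. Around $s=r$, the difference $u-\RE(Ae^{i\kappa s})$ tends to zero locally uniformly, and its derivative tends to zero weakly. So \eqref{flux} gives \eqref{speed}.
\end{proof}

For antiperiodic $u$ with $\cB u=0$, we record the identities
\begin{equation}\label{cut}
\cA(u\cs)=-\tfrac12\sn\,\cH u,\qquad\cA(u\sn)=\tfrac12\cs\,\cH u .
\end{equation}

\begin{lemm}\label{lemm:trans}
Let $u$ be smooth, real and even, with $\|u\|_\infty=1$. Suppose either that $u$ is periodic and $\cA u$ is constant, or that $u$ is antiperiodic and $\cB u=0$. Put $w=u$ in the first case and $w=u\cs$ in the second. Then every limiting amplitude of $w$ is nonzero, and $\av{\dot Vu^2}\le-c_0<0$ for small $\nu$.
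\end{lemm}
\begin{proof}
In the first case the constant $\cA u$ is bounded, as one sees by testing away from the crest. So in both cases $\cA w$ is bounded in $L^k$ for all $k<\infty$, and Lemma \ref{lemm:compact} applies to $w$. Away from the crests $V$ is bounded in $L^2$, so $u$ is locally bounded in $H^1$ there.

Suppose that $A=0$. Then $u$ converges uniformly, along a subsequence, to some $u_0$ with $\|u_0\|_\infty=1$. Repeated use of Lemma \ref{lemm:neck} on $w_\out$ gives $u_0=O(|x|^a)$ for all $a<1$. This contradicts Proposition \ref{prop:unif}(iv). The last assertion follows from \eqref{speed}, since $\av{|\dot V|\sin^2\frac x2}=O(\nu^\delta)$.
\end{proof}

\subsection{Convergence of the resolvent}
\begin{prop}\label{prop:res}
For small $\nu$, the operators $(\cA+i)^{-1}:X'\to L^\infty$ are uniformly bounded. If $\nu\to0$ and $\kappa\ell\to\gamma$ modulo $\pi$, they converge in norm, as operators from $X'$ to $X$, to a compact operator $(\cA^\gamma+i)^{-1}$. Here $\cA^\gamma$ is self-adjoint on $L^2$, and its odd part does not depend on $\gamma$.
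\end{prop}
\begin{proof}
Let $(\cA+i)u=F$, where we may take $F$ smooth. It suffices to prove the uniform bound, and to show that if $F$ converges weakly in $X'$, then $u$ converges in $X$ to a limit determined by $\gamma$ and $\lim F$.

{\it Even functions.} Lemma \ref{lemm:compact} implies, by contradiction, that $\|u\|_\infty\le C(\|\cA u\|_{X'}+\|u\|_{L^2})$. Also $\|u\|_{L^2}^2\le|(F,u)|\le C\|F\|_{X'}\|u\|_\infty$. This gives the bound. Subsequences converge in $X$ by Lemma \ref{lemm:compact}. The difference $w$ of two limits solves $(M-\sV_\out+i\sech s)w=0$. The amplitudes of its real and imaginary parts lie on one real line. Applying \eqref{green} to these parts gives $\int|w|^2\sech s\,ds=0$.

{\it Odd functions.} Take $\phi=\vp$ in \eqref{ground}. In the variable $s$ the kernel there becomes $\sinh^{-2}(s-s')$. Let $g_k$ be the mean of $g=u/\vp$ on $I_k=(-k-1,-k)$, and let $\phi_k$ be the value of $\vp$ at $s=-k$. By Proposition \ref{prop:unif}(i),
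\[
\sum_{k\ge0}\phi_k^2\Big(\int_{I_k}|g-g_k|^2ds+|g_{k+1}-g_k|^2\Big)\le C(\cA u,u),\qquad\phi_{k+j}\le Ce^{-j/3}\phi_k\quad(j\ge0).
\]
Summing the differences $g_{k+1}-g_k$ and using Young's inequality, we get
\[
\int_{s<0}|u|^2ds\le C\big((\cA u,u)+\|u\|_{L^2}^2\big).
\]
The norms $\|\sV\|_{(r)}$ are uniformly bounded, and uniformly small as $r\to+\infty$. Since $M_-$ is positive and elliptic of order one, the same right side controls $\|u\|^2_{H^{1/2}(\Rr)}$. That right side is at most $C|(F,u)|\le C\|F\|_{X'}|u|_0$. The equation then gives $\|u\|_{H^1(\Rr)}\le C\|F\|_{X'}$. The space $H^1(\Rr)$ embeds in $L^\infty$, and compactly in $X$. A limit solves $(M_--\sV_\out+i\sech s)u=\sF$ in $H^1(\Rr)$. It is unique, as one sees by taking imaginary parts.

In both cases the limit $u$ determines $F$. An injective norm limit of resolvents of self-adjoint operators is itself such a resolvent.
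\end{proof}

\section{Proof of the recurrence}
We now prove Theorem \ref{theo:rec}.

\subsection{The order of the four events}
Differentiate $\cA u_*=\alpha$ and pair the result with $u_*$. By Lemma \ref{lemm:trans}, for small $\nu$,
\[
\alpha\dot\beta-\beta\dot\alpha=\av{\dot Vu_*^2}\le-c_0\|u_*\|_\infty^2\le-c_1(\alpha^2+\beta^2).
\]
So, by \eqref{slope} and Proposition \ref{prop:unif}(i), as $\ell$ decreases the slope $\sigma$ decreases around the circle $\Rr\cup\{\infty\}$, with angular speed bounded from below. The thresholds converge and their derivatives tend to zero. Hence in each turn $\sigma$ crosses $\infty,\sigma_*,\sigma_0,\sigma_{1/2},0$ in this order, once each and transversally.

Let $\nu_n^a,\nu_n^b,\nu_n^d$ be the crossings of $\infty,\sigma_*,0$. Then (a) and (d) hold, since the energy satisfies the classical relation $dE=c\,dI$. The first sentence of (b) follows from Proposition \ref{prop:long}.

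By Theorem \ref{theo:all}, $\cB$ can have a kernel only between $\nu_n^d$ and $\nu_n^b$. The kernel is then one-dimensional, and it is even by Lemma \ref{lemm:odd}. The eigenvalue of $\cB$ that vanishes has derivative $-\av{\dot Vu^2}/\av{u^2}>0$, by Lemma \ref{lemm:trans}. So each crossing raises $n(\cB)$ by one as $\nu$ decreases. By \eqref{jump} there is exactly one crossing $\nu_n^c$ in each turn.

For $\mu=\frac12$, the eigenvalue problem is equivalent to
\[
\big(\cB-\lambda(\rho\cH+\cH\rho)-\lambda^2\rho|D|^{-1}\rho\big)u=0
\]
on antiperiodic functions. For real $\lambda$ this operator is real. Its simple eigenvalue near zero is therefore real, and it has a nonzero derivative in $\nu$ at $(\lambda,\nu)=(0,\nu_n^c)$. By the implicit function theorem, every small $\lambda>0$ is an eigenvalue of $\cL_{1/2}$ for some $\nu$ near $\nu_n^c$. This proves (c).

\subsection{The period}
Consider two sequences $\nu\to0$ with limiting phases $\gamma_1$ and $\gamma_2$. Let $(\alpha_j,\beta_j,A_j)$ be limiting data of $u_*/\|u_*\|_\infty$ along them. Then $0\ne A_j\in\Rr A_0e^{-i\gamma_j}$, and \eqref{green} gives
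\[
\pi(\alpha_1\beta_2-\alpha_2\beta_1)=-\tfrac12m'(\kappa)\IM(A_1\bar A_2).
\]
Taking $\gamma_1\ne\gamma_2$ modulo $\pi$ shows that $(\alpha_j,\beta_j)\ne0$. It follows that the two limiting slopes agree if and only if $\gamma_1=\gamma_2$ modulo $\pi$. Thus $\sigma=\sigma^\infty(\kappa\ell)+o(1)$ on the circle $\Rr\cup\{\infty\}$, where $\sigma^\infty$ is a homeomorphism from $\Rr/\pi\mathbb Z$ onto that circle. This gives the asymptotics of $\nu_n^a$, $\nu_n^b$ and $\nu_n^d$.

Let $u_1,u_2$ be two limits of the normalized kernel elements at the points $\nu_n^c$. The odd part of $\cA^\gamma$ is symmetric and independent of $\gamma$. So the second identity in \eqref{cut} gives
\[
\av{\sin x\,(u_2\cH u_1-u_1\cH u_2)}=0.
\]
The first identity in \eqref{cut} and \eqref{green} then give $\IM(A_1\bar A_2)=0$ for the amplitudes of $u_j\cs$. These amplitudes are nonzero, so $\kappa\log\nu_n^c$ converges modulo $\pi$. Since $\nu_n^d<\nu_n^c<\nu_n^b$, its asymptotics follow as well.

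\subsection{The whole spectrum}
Write the operator in \eqref{pencil} as $\mathbb A+\mathbb E_\nu(\lambda,\mu)$, where $\mathbb A=\cA\oplus0$. By Proposition \ref{prop:unif}(i), we have $\rho\le C\varrho^{-2/3}$, and $\varrho^{1-2\delta}\rho$ converges uniformly. So multiplication by $\rho$ converges in norm from $X$ to $X'$. Also $\Lambda_\mu$ maps $X'$ to $X$. Hence $\mathbb E_\nu:X\times\Cc\to X'\times\Cc$ converges in norm, locally uniformly in $(\lambda,\mu)$.

The weight defining $X$ is integrable. So the $L^\infty$ bound in Proposition \ref{prop:res} makes $(\cA+i)^{-1}:X'\to X$ uniformly Hilbert--Schmidt. Its convergence therefore holds in the Schatten norm of order $3$. Using the regularized determinant \cite[Chapter 9]{Si}, we define
\[
\Delta_\nu=\det{}_3\big(1+(\mathbb A+i)^{-1}(\mathbb E_\nu-i)\big).
\]
It is holomorphic, and by elliptic regularity it vanishes exactly at the eigenvalues. It converges to a limit $\Delta^\gamma$ along every sequence with phase tending to $\gamma$ modulo $\pi$. This implies that $\Delta^\gamma$ is continuous in $\gamma$, and it proves \eqref{recur}.

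It remains to show that $\Delta^\gamma\not\equiv0$. The identities \eqref{explicit} for $\vp_1$ and the normalized $u_*$ pass to the limit, and so does \eqref{det}. The odd part of $\cA^\gamma$ is nonnegative. Its kernel is spanned by the limit of $\vp$, by Fatou's lemma in \eqref{ground}.

The even solutions of $\cA^\gamma u=\alpha$ form a one-dimensional space. Indeed, by symmetry the pairs $(\alpha,\av u)$ of any two solutions are proportional. If $\alpha=\av u=0$, pair $u$ with limits of the solutions in Proposition \ref{prop:unif}(iii). This gives $\av{uF}=0$ for every smooth even $F$ supported away from the crest, so $u=0$.

These are the only facts used in the proof of \eqref{smallmu}. Hence $\Delta^\gamma(0,\mu)\ne0$ for small $\mu>0$, and therefore for all but finitely many $\mu\in[0,\frac12]$. Hurwitz's theorem gives the last statement of Theorem \ref{theo:rec}.

Finally, if $\sigma$ stays bounded, the kernel of every limit $\cA^\gamma$ is spanned by the limit of $\vp$. So the inverse of $\cA$ on $\vp^\perp$ is uniformly bounded from $X'$ to $X$. The function $\mathcal P$ in Proposition \ref{prop:long} is then holomorphic and bounded on a bidisc independent of $n$. This proves the second sentence of (b). \qed

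\appendix
\section{Proof of Propositions \ref{prop:branch} and \ref{prop:unif}}
The results of this appendix are uniform forms of the nondegeneracy of Nekrasov's equation.

\subsection{A priori bounds}
Since $V>0$, on $(0,\pi)$ we have
\begin{equation}\label{apriori}
(G\cos\theta)'\ge0,\qquad G\sin\theta\le3x,\qquad\max(\nu,x/4)\le G\le\nu+3x .
\end{equation}
The second inequality follows from $(G\sin\theta)'\le3$. For the bound $G(x_0)\ge x_0/4$, use \eqref{ground} with $\phi=\theta$ and $v=\sin(\pi x/x_0)1_{|x|<x_0}$. Then note that $(|D|v,v)\le\frac\pi{x_0}\av{v^2}$ and $\sin\theta\ge0.9\,\theta$.

\begin{lemm}\label{lemm:Theta}
The number $\Theta=\av{(1-\cos x)\cos\theta/G}$ is less than $1$, and $\sup_{\nu\le1/2}\Theta<1$.
\end{lemm}
\begin{proof}
Taking $\phi=\theta$ and $v=\sin x$ in \eqref{ground} gives $\av{2\sin^2x\sin\theta/(\theta G)}\le1$. Also $2\sin^2x-(1-\cos x)$ is the derivative of $(1-\cos x)\sin x$. Integrating by parts, we get
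\[
1-\Theta\ge\Big\langle\frac{1-\cos x}G\Big[\frac{3\sin\theta\sin x}G+1-\cos\theta-2(1+\cos x)\Big(1-\frac{\sin\theta}\theta\Big)\Big]\Big\rangle .
\]
By \eqref{apriori}, $\sin x\ge x\cos^2\frac x2\ge\frac13G\sin\theta\cos^2\frac x2$. So the bracket is at least
\[
\big(\sin^2\theta+1-\cos\theta-\tfrac23\theta^2\big)\cos^2\tfrac x2\ge\tfrac18\theta^2\cos^2\tfrac x2 .
\]
For $\nu\le\frac12$, the inequality $G(\pi)\ge\pi/4$ bounds $\int_0^\pi\theta$ from below. This gives the uniformity.
\end{proof}

\subsection{The linearized equation}
For real even $\tau$, put
\[
f=\tau+i\cH\tau,\qquad\cN\tau=(G\tau)'+\cos\theta\,\cH\tau,\qquad[\tau]_a=\|f\|_a+\|\varrho f'\|_a .
\]
If $\tau$ is smooth and $\tau(0)=0$, then $f^2/\varrho^2=-e^{ix}f^2/(1-e^{ix})^2$ has mean zero. So $\cH$ is a contraction on even functions in $L^2(\varrho^{-2})$, as it is in $L^2$. By interpolation and duality, for $0\le a\le2$ it is a contraction on even functions in $L^2(\varrho^{-a})$ and on odd functions in $L^2(\varrho^a)$.

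\begin{lemm}\label{lemm:coer}
The map $\tau\mapsto(\cN\tau,\tau(0))$ is a bijection from smooth even functions to pairs of a smooth odd function and a number. There is $\delta\in(0,\frac18)$ such that, for $\nu\le\frac12$,
\[
[\tau]_{\pm\delta}\le C\|\cN\tau\|_{\pm\delta}\ \text{ if }\tau(0)=0,\qquad[\tau]_{-\delta}\le C\big(\|\cN\tau\|_{-\delta}+\nu^\delta|\tau(0)|\big)\ \text{ in general}.
\]
\end{lemm}
\begin{proof}
Let $\tau(0)=0$ and let $|a|$ be small. On $(0,\pi)$ consider the multiplier
\[
\Omega=(1+e^{ix})(1-e^{ix})^{-1-2a}=i\cot\tfrac x2\,\varrho^{-2a}e^{ia(\pi-x)},\qquad w=\IM\Omega\ge0 .
\]
Then $w(\pi)=0$, $-w'=(1+O(a))\varrho^{-2a}/(1-\cos x)$ and $|\RE\Omega|\le C|a|\varrho^{-1-2a}$. The mean value property for $\Omega f^2$ reads
\[
\pi\av\tau^2=\int_0^\pi\RE\Omega\,\big(\tau^2-(\cH\tau)^2\big)+\int_0^\pi\frac w{G\cos\theta}\big((G\tau)^2\big)'-2\int_0^\pi\frac{w\,\tau\,\cN\tau}{\cos\theta}.
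\]
Put
\[
\mathcal I=\int_0^\pi\frac{G\varrho^{-2a}\tau^2}{(1-\cos x)\cos\theta}\,dx .
\]
By \eqref{apriori}, $\|\tau\|_a^2\le C\mathcal I$. So the first integral is $O(a)\mathcal I$. After an integration by parts, the second is at least $(1-C|a|)\mathcal I$, because $G\cos\theta$ is nondecreasing. By Cauchy--Schwarz, the left side is at most $(\Theta+C|a|)\mathcal I$. Hence
\begin{equation}\label{coer}
(1-\Theta-C|a|)\,\mathcal I\le C\|\tau\|_a\|\cN\tau\|_a .
\end{equation}
The case $a=0$ gives injectivity. Bijectivity follows, since the map is a compact perturbation of the isomorphism $\tau\mapsto((G\tau)',\tau(0))$ between Sobolev spaces.

For $\nu\le\frac12$ and $a=\pm\delta$ small, \eqref{coer} bounds $\|\tau\|_a$. The definition of $\cN$ then bounds $\|\varrho\tau'\|_a$, and the mapping properties of $\cH$ give the first estimate. For the second, subtract $\tau(0)\RE\big(\nu/(\nu+1-e^{ix})\big)$ from $\tau$.
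\end{proof}

Next we relate $\cN$ to $\cA$. Given a real even $u$ and a constant $\alpha$, put
\begin{equation}\label{convert}
h=\frac{u+i\cH u}W,\qquad f=-iWh'-\tfrac23\alpha,\qquad\tau=\RE f,\qquad F=\cA u-\alpha .
\end{equation}
By \eqref{plot}, $c^2|W|^2(\tau-\frac13\alpha-F)=\RE h$. Differentiating this identity, and also evaluating it at the crest, we find
\begin{equation}\label{conj}
\cN\tau=GF'+2F\sin\theta,\qquad u(0)=\nu\big(\tau(0)-\tfrac13\alpha-F(0)\big).
\end{equation}
Conversely, $\tau$ and $u(0)$ may be prescribed freely. They determine $\alpha=-\frac32\av\tau$ and
\begin{equation}\label{inverse}
(u+i\cH u)(x)=\frac{W(x)}{W(0)}u(0)+iW(x)\int_0^x\frac{f-\av\tau}W .
\end{equation}
The two relations \eqref{conj} then determine $F$.

\subsection{Proof of Proposition \ref{prop:branch}}
The assertions about $\cA$ follow from \eqref{conj}, \eqref{inverse} and Lemma \ref{lemm:coer}.

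The derivative of \eqref{nek} with respect to $\theta$ is Fredholm of index zero between Sobolev spaces of odd functions. If $\vartheta$ is in its kernel, then $\tau=G^{-1}\int_0^x\vartheta\cos\theta$ satisfies $\vartheta=-\cH\tau$, $\cN\tau=0$ and $\tau(0)=0$. So $\vartheta=0$. By the implicit function theorem and \eqref{K}, $\mathscr C$ is an analytic graph over an interval of values of $\nu$.

The identity $\av{\theta\sin x}=\av{G^{-1}\sin\theta\sin x}$ shows that $\nu<1$, and that $\theta$ can tend to zero at a positive value of $\nu$ only if this value is $1$. The small waves have $\nu$ close to $1$. For $\nu$ bounded away from zero, \eqref{nek} bounds $\theta$ in every Sobolev space. By \eqref{amick} and \eqref{K}, a nonzero limit is again a Stokes wave. So the interval is $(0,1)$. \qed

\subsection{Proof of Proposition \ref{prop:unif}}
(i) The bounds on $G$ and the upper bound on $\vp$ follow from \eqref{apriori}. That estimate also shows that, for a fixed large $L$, the function $G$ at least doubles on $(x_1,Lx_1)$ whenever $\nu\le x_1\le\pi/L$. Choose $x_1\asymp\nu+x$. Since $3\theta=\int K\,d\log G$ and $K\ge\frac2\pi e^{-|s-s'|}$, we get $\theta\ge Cx/(\nu+x)$ on $(0,\frac\pi2]$, with $C>0$. This is the lower bound on $\vp$.

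The function $\tau=\dot G/(3G)$ satisfies $\dot\theta=-\cH\tau$, $\cN\tau=0$ and $\tau(0)=\frac13$. Hence $[\tau]_{-\delta}\le C\nu^\delta$. Integrating in $\ell$, we see that $\theta$ converges to some $\theta_0$, both in $\|\cdot\|_{-\delta}$ and in $H^1$ away from the crest. So $G$ converges uniformly to $G_0=3\int_0^x\sin\theta_0\asymp x$. The rest of (i) follows from $\log c^2=\av{\log G}$, $2Y=c^2-(cG)^{2/3}$ and $N=-\av Y\ge b/4$.

(ii) We have $\dot V=-(\dot\theta\sin\theta+3\tau\cos\theta)/G-\dot\theta'$, which gives the first bound. Let $\mathcal D=\nu\p_\nu+\p_s$ and $\tau_1=(\mathcal DG/G-1)/3$. The operator $\sin x\,\p_x$ preserves analytic type. Therefore
\[
\mathcal D\theta=-\cH\tau_1,\qquad\tau_1(0)=0,\qquad\cN\tau_1=(\cos x-1)\sin\theta .
\]
So $[\tau_1]_\delta\le C$. The second bound follows from
\[
\mathcal D\sV=\frac{\sin x}G\big[(\cos x-1-3\tau_1)\cos\theta-\sin\theta\,\mathcal D\theta\big]-\p_s\mathcal D\theta .
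\]
Integrating the two bounds in $\ell$ gives $\sV_\out$, $\sV_\inn$ and the rates of convergence. Letting $\nu\to0$ also shows that $|\p_s\sV_\out|_{-\delta}$ and $\|\p_s\theta_0\|_\delta$ are finite. So $\sV_\out$ tends to a limit at $-\infty$ with error $O(e^{\delta s})$. Likewise $\theta_0$ has a limit at the crest, which is positive by \eqref{apriori}.

Consequently $\sin x\sin\theta_0/G_0\to\frac13$ at the crest. The kernel $K$ has integral $\frac\pi2$ in the variable $s'$, so \eqref{nek} gives $\theta_0\to\frac\pi6$. (This is the Stokes corner \cite{AFT}.) Thus $\sV_\out\to\frac13\cot\frac\pi6=v_*$. The last estimate in (ii) follows by comparing $\sV$ with $\sV_\out$ for $r\ge\ell$, and with $\sV_\inn(\cdot-\ell)$ for $r\le\ell$.

(iii) Choose $\tau(0)=0$ in \eqref{conj}. Then $\|f\|_{-\delta}+|\alpha|\le CB$ and $u(0)=-\nu\alpha/3$. Now use \eqref{inverse}, Cauchy--Schwarz, and the bounds $|W(x)/W(x')|\le C(x/x')^{1/3}$ for $x'\le x$ and $|W(x)/W(0)|\le C(1+x/\nu)^{1/3}$.

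(iv) Let $W_0$ be the limit of $W$. Since $u$ is bounded, $|D|u$ has no singular part at the crests. By (ii), it belongs to $L^2(\varrho^{2a-1})$ for every $a\in(0,1)$. As $\cH$ is bounded on these spaces, $H=u+i\cH u$ satisfies $H'\in X$ and $H=O(|x|^a)$ for all $a<1$. The function $\sin x\,W_0'/W_0$ is of analytic type and is uniformly locally square integrable in $s$.

Define $h,f,\tau$ by \eqref{convert}, with $W_0$ in place of $W$. Then $f$ belongs to $X$ and is of analytic type, and $\cN\tau=0$ on $(0,\pi)$ with the limiting coefficients. The proof of \eqref{coer} applies with $a=-\delta$. Indeed, $\Omega f^2$ belongs to the Hardy class $H^1$, and the boundary term at the crest vanishes along a sequence because $\|\tau\|_{-\delta}<\infty$. In the antiperiodic case the mean of $\Omega f^2$ is zero, and the weighted bound for $\cH$ has the same proof.

Hence $f=0$, so $\alpha=0$ and $h$ is constant. Since $h=H/W_0$ tends to zero at the crest, $u=0$. \qed

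\end{document}
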